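\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage{enumitem}
\usepackage{thm-restate}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Spheres of Every Dimension in Classes of VC-Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{spherical dimension} of a concept class is the largest dimension of a sphere that maps antipodally into its space of realizable distributions. Chornomaz, Moran and Waknine conjectured that it is bounded by a function of the VC-dimension. We disprove this at the first possible value: there are finite intersection-closed classes of VC-dimension $2$ and dual VC-dimension at most $2$ with arbitrarily large spherical dimension.

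It follows that in every dimension, linear classifiers with a sufficiently large margin have a disambiguation of VC-dimension $2$. For a fixed margin, in contrast, Bourneuf, Kiladjian and Thomass\'e showed that the VC-dimension must tend to infinity. It also follows that no function of the VC-dimension bounds the list replicability number of a finite class, or the least VC-dimension of an extremal class containing it. The latter rules out the embedding conjecture of Floyd and Warmuth with any bound. It also contradicts a published theorem on intersection-closed classes, in whose proof we locate an error.

The classes are obtained by iterating a power-set construction. Each step preserves the absence of one $3\times3$ submatrix, and after a single suspension it has the topological effect of a cone.
\end{abstract}

\section{Introduction}

A matrix over $\{0,1,\star\}$ is called \emph{partial}, and its \emph{disambiguations} are the binary matrices that agree with it wherever it is not $\star$. When the rows are read as concepts and the columns as points, a disambiguation extends a class of partial classifiers to a class of total ones. The basic problem is to understand what forces such an extension to have large VC-dimension.

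The main test case, proposed by Alon, Hanneke, Holzman and Moran~\cite{AHHM22}, is the class of linear classifiers with margin. For $0<\varepsilon<\pi/2$, its matrix has rows and columns indexed by the unit sphere $\Sp^d$, and entries
\[
M_\varepsilon^d[x,y]=
\begin{cases}
0, & \dist(x,y)\leq\varepsilon,\\
1, & \dist(x,y)\geq\pi-\varepsilon,\\
\star, & \text{otherwise},
\end{cases}
\]
where $\dist$ is the spherical distance. The margin is $\cos\varepsilon$. Write $D(d,\varepsilon)$ for the least VC-dimension of a disambiguation of $M_\varepsilon^d$. Bourneuf, Kiladjian and Thomass\'e~\cite{BKT26} recently used Ramsey theory to prove that $D(d,\varepsilon)\to\infty$ as $d\to\infty$, for every fixed $\varepsilon$.

Earlier lower bounds for this matrix, on sign-rank~\cite{HHM23} and on list replicability~\cite{BHHLT26a}, come from the Borsuk--Ulam theorem. They use only the topology of the sphere, so they do not weaken as $\varepsilon$ tends to $0$. It is natural to expect the same of VC-dimension. Chornomaz, Moran and Waknine~\cite{CMW25} showed that this expectation amounts to a general statement about total concept classes, which we now describe.

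\smallskip

A \emph{class} is a family $\cH$ of subsets of a finite set $V$. A vector $z\in\R^V$ with $\|z\|_1=1$ encodes the labeled distribution in which $v$ has probability $|z_v|$ and is labeled by the sign of $z_v$. A set $H$ \emph{realizes} $z$ if it contains every $v$ with $z_v>0$ and no $v$ with $z_v<0$. Let $\Delta(\cH)$ be the set of such vectors that are realized by a member of $\cH$. The \emph{spherical dimension} $\sd(\cH)$ is the largest $d$ for which there is a continuous map
\[
g:\Sp^d\to\Delta(\cH)\qquad\text{with}\qquad g(-x)=-g(x)\ \text{ for all } x.
\]
The distributions on a shattered set of size $k$ form a sphere of dimension $k-1$. Spherical dimension is thus a topological relaxation of VC-dimension, and the question is whether the two are bounded together.

\begin{conjecture}[\cite{CMW25}]\label{conj:sd}
There is a function $f$ such that every class of VC-dimension at most $k$ has spherical dimension at most $f(k)$.
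\end{conjecture}

This is the weakest of three conjectures in~\cite{CMW25}. The other two predict explicit bounds in terms of the VC-dimension and the dual VC-dimension. Frick, Hosseini and Vasileuski~\cite[Question~9]{FHV26} asked the same question for the $\mathbb Z_2$-coindex of the \emph{sign complex} $\Delta(\cH)\cup-\Delta(\cH)$, and observed that a positive answer would make PAC learnability a topological property. Blondal, Hatami, Hatami, Lalov and Tretiak~\cite[Problem~1.18]{BHHLT26b} asked it for the $\mathbb Z_2$-index. Both parameters are at least $\sd(\cH)$.

The conjecture holds for $k=1$, with $f(1)=1$, and it holds for extremal classes~\cite{CMW25}. Frick, Hosseini, Myzelev, Narnapatti and Vasileuski~\cite{FHMNV26} proved that a class of bounded VC-dimension on $N$ points has index $O(\log^2N)$. Projective planes, which have VC-dimension $2$ and polynomially large sign-rank, have bounded index~\cite{BHHLT26b,Zhang26}.

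We show that the conjecture fails for $k=2$, so all these questions have negative answers. The counterexamples satisfy a much stronger restriction than bounded VC-dimension. Call a class \emph{$J_3$-free} if its incidence matrix does not contain
\[
J_3=\begin{bmatrix}0&1&1\\1&0&1\\1&1&0\end{bmatrix},
\]
up to permutations of rows and of columns. Three shattered columns contain $J_3$, and so do three shattered rows.

\begin{restatable}{theorem}{mainsd}\label{thm:sd}
For every $d\geq1$, there is a finite intersection-closed $J_3$-free class $\cH_d$ with $\sd(\cH_d)\geq d$. In particular, $\cH_d$ has VC-dimension and dual VC-dimension at most $2$.
\end{restatable}

The class is explicit. Its domain is obtained from a set of size $2d+2$ by passing $d$ times to the set of nonempty subsets. Through the correspondence of~\cite{CMW25}, it determines $D(d,\varepsilon)$ for all small $\varepsilon$.

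\begin{restatable}{theorem}{mainsphere}\label{thm:sphere}
For every $d\geq2$, there is $\varepsilon_d>0$ such that $D(d,\varepsilon)=2$ for all $0<\varepsilon\leq\varepsilon_d$.
\end{restatable}

Together with the theorem of~\cite{BKT26}, this gives
\[
\lim_{\varepsilon\to0}\,\lim_{d\to\infty}D(d,\varepsilon)=\infty
\qquad\text{and}\qquad
\lim_{d\to\infty}\,\lim_{\varepsilon\to0}D(d,\varepsilon)=2 .
\]
The obstruction found there is therefore a metric one, and no argument that is insensitive to $\varepsilon$ can detect it.

\smallskip

Theorem~\ref{thm:sd} also settles two problems whose statements involve no topology. A class is \emph{extremal}, or \emph{ample}, if it has exactly as many members as shattered sets. This includes the \emph{maximum} classes, which attain the Sauer--Shelah bound. Extremal classes have sample compression schemes whose size is their VC-dimension~\cite{FW95,MW16}. As a route to the sample compression conjecture, Floyd and Warmuth~\cite{FW95} proposed to embed every class of VC-dimension $k$ in a maximum class of VC-dimension $O(k)$. Chase, Chornomaz, Hanneke, Moran and Yehudayoff~\cite{CCHMY24} showed that an exponential increase can be necessary, even for embeddings in extremal classes. Their obstruction is the dual VC-dimension, which is at most exponential in $k$. We show that no function of $k$ suffices.

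The \emph{list replicability number}~\cite{CMY23} of a class is the least $\ell$ such that, for every accuracy and confidence, some learner has the following property: for each realizable distribution there is a list of $\ell$ accurate hypotheses that contains its output with the required confidence. We show that this number is not bounded in terms of the VC-dimension, even for finite classes.

\begin{corollary}\label{cor:applications}
For every $d\geq1$, the class $\cH_d$, of VC-dimension at most $2$, has the following properties.
\begin{enumerate}[label=\alph*)]
\item Every extremal class containing $\cH_d$ has VC-dimension at least $(d+1)/2$.
\item The list replicability number of $\cH_d$ is at least $(d+3)/2$.
\end{enumerate}
\end{corollary}

\begin{proof}
We use two inequalities from~\cite{CMW25}. An extremal class of VC-dimension $k$ has spherical dimension at most $2k-1$. A finite class with positive spherical dimension and list replicability number $\ell$ has spherical dimension at most $2\ell-3$. Since adding members to a class cannot decrease its spherical dimension, both statements follow from Theorem~\ref{thm:sd}.
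\end{proof}

Corollary~\ref{cor:applications} conflicts with a published statement. Rubinstein and Rubinstein~\cite[Theorems~4.1 and~4.4]{RR22} assert that every intersection-closed class of VC-dimension $k$ lies in an extremal class of VC-dimension at most $11k$. Their proof rests on a lemma that fails for a class with three members on four points. We give this example in Appendix~\ref{sec:rr}.

Our last result extends Theorem~\ref{thm:sphere} beyond spheres and antipodal pairs. At the price of one more unit of VC-dimension, close pairs can be separated from pairs at any prescribed distance, in any compact space.

\begin{restatable}{theorem}{maincompact}\label{thm:compact}
For every compact metric space $X$ and every $\eta>0$, there are $\varepsilon>0$ and a matrix $c:X\times X\to\{0,1\}$ of VC-dimension at most $3$ such that $c(x,y)=0$ whenever $\dist(x,y)\leq\varepsilon$, and $c(x,y)=1$ whenever $\dist(x,y)\geq\eta$.
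\end{restatable}

For instance, $[0,1]^d$ is covered by the interiors of arbitrarily small sets that form a family of VC-dimension at most $3$. By Lebesgue's covering theorem, some point lies in at least $d+1$ of these sets.

Two quantitative problems remain open. On $N$ points, our classes have spherical dimension at least $(1-o(1))\log^*N$, far below the upper bound $O(\log^2N)$. Also, Conjecture~\ref{conj:sd} would have implied the conjectured uniform lower bound for disambiguations of Gap-Hamming matrices~\cite[Conjecture~39]{FHV26}. Our results close that route but do not decide the conjecture.

\subsection*{Overview of the proofs}

A family $\cF$ of sets determines a simplicial complex $K$, whose simplices are the nonempty subsets of its members. An antipodal map from a sphere is built one dimension at a time: once it is null-homotopic, it extends over one hemisphere of the next sphere, and over the other by symmetry. We therefore need an operation on families that kills homotopy and can be repeated indefinitely.

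\paragraph{A cone without its apex.}
Adding one new point to all members of $\cF$ turns $K$ into a cone. But all members then intersect, so they can no longer separate a region of the sphere from its antipode. Instead, we take the subsets of the ground set $V$ as new points. For each $F\in\cF$, the subcubes of $\{0,1\}^V$ with free coordinates $F$ become new sets. A short argument shows that this preserves $J_3$-freeness. The empty set plays the role of the apex, as it lies in a subcube of every direction $F$. We delete it, and call the result the \emph{lift}.

\paragraph{Why the apex is not needed.}
For each $v\in V$, the map $r_v:A\mapsto A\cup\{v\}$ sends the copy of $K$ in the lift into a cone with apex $\{v\}$. After a subdivision, each simplex of this copy is also fixed by some $r_v$. The first fact says that $\prod_v(\id-r_v)$ fixes the reduced homology classes coming from $K$, and the second that it annihilates them. These classes therefore vanish.

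The copy of $K$ need not be null-homotopic. If $K$ is a $4$-cycle, the lift is a punctured torus up to homotopy, and $K$ is its boundary. After one suspension, however, maps can be subtracted, and the same calculation gives a null-homotopy. A single suspension serves for all the iterations. It comes for free in the space of realizable distributions, where the positive and the negative distributions supply the two cones.

\paragraph{Related constructions.}
Before the empty set is deleted, the lift is Danzer's power complex~\cite{Danzer84}, which is a thickened form of the real moment-angle complex. Osajda~\cite{Osajda13} iterated a similar thickening to raise cohomological dimension while excluding induced squares. Our suspension argument is of the kind used for the stable splitting of polyhedral products~\cite{BBCG10}; see also~\cite{IK19}. The idea of replacing cones by spaces that only kill homology goes back to Kan and Thurston~\cite{KT76}. We prove directly everything that we need from this circle of ideas.

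\subsection*{Preliminaries}

A set of columns of a binary matrix is \emph{shattered} if the rows show all binary patterns on it. The \emph{VC-dimension} is the supremum of the sizes of such finite sets, and the \emph{dual VC-dimension} is that of the transpose. For a class, we use the incidence matrix with one row per member and one column per point. Repeating rows or columns, and complementing columns, do not change the VC-dimension.

We identify a finite simplicial complex with the space of probability vectors on its vertices whose support is a simplex. All maps between spaces are continuous. For a complex $K$ and a finite nonempty set $Q$, the \emph{join} $K*Q$ is the union of $|Q|$ cones with common base $K$ and apexes in $Q$. The \emph{suspension} $SK$ is $K\times[-2,2]$ with each end collapsed to a point, and the suspension of a map $\beta$ is $S\beta(x,t)=(\beta(x),t)$. If $K$ has a base vertex, the \emph{reduced suspension} $\Sigma K$ is obtained by also collapsing the segment through that vertex.

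We use three standard facts about finite CW complexes \cite[Chapter~0 and Sections~4.3, 4.A]{Hatcher02}.
\begin{enumerate}[label=(T\arabic*)]
\item\label{t:hep} Let $Y$ be a subcomplex of $X$. A map on $X$ that is null-homotopic on $Y$ is homotopic to a map that factors through $X/Y$. If $Y$ is contractible, then $X\to X/Y$ is a homotopy equivalence. In particular, so is $SK\to\Sigma K$.
\item\label{t:based} A map into a connected complex is homotopic to a based map. A based map that is null-homotopic is null-homotopic through based maps.
\item\label{t:group} Based homotopy classes of maps $\Sigma X\to Z$ form a group, in which $a+b$ is concatenation and $-a$ is reversal in the suspension coordinate. Every based map $\beta$ into $X$ satisfies $(a-b)\circ\Sigma\beta=a\circ\Sigma\beta-b\circ\Sigma\beta$.
\end{enumerate}

\section{A substitute for coning}

We define the lift and prove its two properties, one combinatorial and one topological. We then iterate it.

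\subsection{The power-set lift}

A \emph{cover} is a pair $(V,\cF)$, where $V$ is a finite nonempty set and $\cF$ is a family of nonempty sets with union $V$. Its \emph{complex} has vertex set $V$, and its simplices are the nonempty subsets of members of $\cF$.

Let $V^+$ be the set of nonempty subsets of $V$. For $A\subseteq V$ and $F\in\cF$, let
\begin{equation}\label{eq:box}
[A,F]=\{(A\setminus F)\cup R : R\subseteq F\}\setminus\{\emptyset\}.
\end{equation}
Thus $[A,F]$ consists of the elements of $V^+$ that agree with $A$ outside $F$. The \emph{lift} of $(V,\cF)$ is the cover $(V^+,\cF^+)$, where
\[
\cF^+=\{[A,F] : A\subseteq V,\ F\in\cF\}.
\]
We write $K$ and $K^+$ for the complexes of a cover and of its lift. If $v\in F$, then $\{v\}\in[\emptyset,F]$. Hence $v\mapsto\{v\}$ defines a simplicial map $\iota:K\to K^+$.

\begin{lemma}[Preservation of $J_3$-freeness]\label{lem:free}
If $\cF$ is $J_3$-free, then so is $\cF^+$.
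\end{lemma}

\begin{proof}
Suppose that there are $A_1,A_2,A_3\in V^+$ and members $[B_j,F_j]$ of $\cF^+$, for $j=1,2,3$, such that $A_i\in[B_j,F_j]$ if and only if $i\neq j$.

Fix $i$, and let $j,k$ be the other two indices. The sets $A_j$ and $A_k$ agree with $B_i$ outside $F_i$, and $A_i$ does not. So there is a point $v_i\notin F_i$ at which $A_i$ differs from both $A_j$ and $A_k$. The sets $A_i$ and $A_k$ both belong to $[B_j,F_j]$, so they agree outside $F_j$. Since they differ at $v_i$, we have $v_i\in F_j$. Exchanging $j$ and $k$ gives $v_i\in F_k$.

Thus $v_i\in F_j$ if and only if $i\neq j$, and $\cF$ contains $J_3$.
\end{proof}

\subsection{Null-homotopy after one suspension}

The next lemma is the homotopical form of the calculation with $\prod_v(\id-r_v)$ in the overview. We treat one factor at a time.

\begin{lemma}[Compatible retractions]\label{lem:retractions}
Let $T$ be a finite connected CW complex that is the union of subcomplexes $T_1,\ldots,T_m$ with a common vertex. For each $i$, let $r_i:T\to T$ be a retraction onto $T_i$ such that $r_i(T_j)\subseteq T_j$ for all $j$. Let $K$ be a finite nonempty complex, and let $\beta:K\to T$ be a map such that every $r_i\circ\beta$ is null-homotopic. Then $S\beta:SK\to ST$ is null-homotopic.
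\end{lemma}

\begin{proof}
Take the common vertex as the base point of $T$, so that each $r_i$ is based. Choose a base vertex of $K$. By~\ref{t:based}, we may assume that $\beta$ is based, and then each $r_i\circ\beta$ is null-homotopic through based maps. By~\ref{t:hep}, the map $S\beta$ is null-homotopic if and only if $\Sigma\beta$ is.

We argue by induction on $m$. If $m=1$, then $r_1$ is the identity, and $\beta$ itself is null-homotopic.

Let $m\geq2$, and let $q:T\to T/T_1$ be the quotient map. The complex $T/T_1$ is connected, and it is the union of the subcomplexes $q(T_2),\ldots,q(T_m)$, all of which contain the base point. Let $i\geq2$. Since $r_i(T_1)\subseteq T_1$, the map $r_i$ induces a self-map $\bar r_i$ of $T/T_1$. It is a retraction onto $q(T_i)$, and it sends each $q(T_j)$ into itself. Moreover, $\bar r_i\circ q\circ\beta=q\circ r_i\circ\beta$ is null-homotopic. By induction, $\Sigma(q\circ\beta)$ is null-homotopic.

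Using~\ref{t:group}, define
\[
h=\id-\Sigma r_1:\Sigma T\to\Sigma T.
\]
Since $r_1$ is the identity on $T_1$, the restriction of $h$ to $\Sigma T_1$ is the inclusion minus itself, which is null-homotopic. We have $\Sigma T/\Sigma T_1=\Sigma(T/T_1)$, so~\ref{t:hep} gives a map $\bar h$ with $h\simeq\bar h\circ\Sigma q$. As $r_1\circ\beta$ is null-homotopic through based maps, we obtain
\[
\Sigma\beta\ \simeq\ \Sigma\beta-\Sigma(r_1\circ\beta)\ =\ h\circ\Sigma\beta\ \simeq\ \bar h\circ\Sigma(q\circ\beta).
\]
The last map is null-homotopic.
\end{proof}

We apply this to the maps $A\mapsto A\cup\{v\}$.

\begin{lemma}[The lift acts as a cone]\label{lem:null}
For every cover, the map $S\iota:SK\to SK^+$ is null-homotopic. So is the map $\iota*\id:K*Q\to K^+*Q$, for every finite nonempty set $Q$.
\end{lemma}

\begin{proof}
For $v\in V$, let $T_v$ be the subcomplex of $K^+$ induced by the vertices $A$ with $v\in A$. Let $T=\bigcup_{v\in V}T_v$. The vertex $V$ belongs to every $T_v$. If $A\in V^+$ and $v\in F\in\cF$, then $A$ and $A\cup\{v\}$ lie in $[A,F]$ and have a common element, so they span a simplex of $T$. Adding one element at a time, we can therefore walk in $T$ from any vertex to $V$. Hence $T$ is connected.

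Let $r_v(A)=A\cup\{v\}$. This map sends $[A,F]$ into $[A\cup\{v\},F]$, so it is simplicial on $K^+$. Its image lies in $T_v$, it is the identity on $T_v$, and it sends every $T_w$ into itself.

Define $\beta:K\to K^+$ on the barycentric subdivision of $K$, by sending the barycenter of a simplex $\sigma$ to the vertex $\sigma\in V^+$ and extending linearly. A simplex of the subdivision is a chain $\sigma_0\subsetneq\cdots\subsetneq\sigma_s$ of nonempty subsets of some $F\in\cF$. These sets all lie in $[\emptyset,F]$, and they all contain $\sigma_0\neq\emptyset$. Thus $\beta$ is well defined and takes its values in $T$.

Let $\mu\in K$, and let $F\in\cF$ contain its support. Both $\iota(\mu)$ and $\beta(\mu)$ lie in the simplex $[\emptyset,F]$ of $K^+$. The straight-line homotopy therefore shows that $\iota\simeq\beta$ as maps into $K^+$. Likewise, $r_v(\beta(\mu))$ and the vertex $\{v\}$ both lie in the simplex
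\[
\{R\cup\{v\}:R\subseteq F\}\subseteq[\{v\},F]
\]
of $T_v$. Hence $r_v\circ\beta$ is homotopic in $T$ to the constant map with value $\{v\}$. By Lemma~\ref{lem:retractions}, the map $S\beta$ is null-homotopic in $ST\subseteq SK^+$. So $S\iota$ is null-homotopic.

For the second statement, fix $q_0\in Q$, and collapse the cone with apex $q_0$ in both $K*Q$ and $K^+*Q$. By~\ref{t:hep}, the two quotient maps are homotopy equivalences. The quotients are wedges of $|Q|-1$ copies of $SK$ and of $SK^+$, and $\iota*\id$ induces the map $S\iota$ on each copy. By the first statement and~\ref{t:based}, each of these maps has a null-homotopy that fixes the wedge point. The induced map is thus null-homotopic, and so is $\iota*\id$.
\end{proof}

\subsection{Iterating the lift}

For a finite nonempty set $\sigma$, let $V_0(\sigma)=\sigma$, and let $\cF_0(\sigma)$ be the family of its singletons. For $n\geq0$, let $(V_{n+1}(\sigma),\cF_{n+1}(\sigma))$ be the lift of $(V_n(\sigma),\cF_n(\sigma))$. Write $K_n(\sigma)$ for the complex of $(V_n(\sigma),\cF_n(\sigma))$. In our applications, $\sigma$ ranges over the simplices of a complex, and we need to know how these covers fit together.

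\begin{lemma}[Iterated lifts]\label{lem:tower}
Let $n\geq0$, and let $\rho,\sigma$ be finite nonempty sets.
\begin{enumerate}[label=\alph*)]
\item\label{i:free} The family $\cF_n(\sigma)$ is $J_3$-free.
\item\label{i:mono} If $\rho\subseteq\sigma$, then $V_n(\rho)\subseteq V_n(\sigma)$ and $\cF_n(\rho)\subseteq\cF_n(\sigma)$. In particular, $K_n(\rho)\subseteq K_n(\sigma)$.
\item\label{i:disj} If $\rho\cap\sigma=\emptyset$, then $V_n(\rho)\cap V_n(\sigma)=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
All three statements are clear for $n=0$, and we use induction. The step for~\ref{i:free} is Lemma~\ref{lem:free}. For~\ref{i:mono}, the set $[A,F]$ in~\eqref{eq:box} depends only on $A$ and $F$, and not on the ground set. For~\ref{i:disj}, two disjoint sets have no nonempty subset in common.
\end{proof}

Property~\ref{i:disj} is the reason for deleting the empty set. The maps $\iota:K_n(\sigma)\to K_{n+1}(\sigma)$ are given by the same formula for all $\sigma$, so they commute with the inclusions in~\ref{i:mono}.

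\section{Spheres and disambiguations}

We now map a sphere into the suspension of an iterated lift, and from there into a space of realizable distributions. This proves Theorem~\ref{thm:sd}. Rounding the map gives Theorem~\ref{thm:sphere}, and a version without symmetry gives Theorem~\ref{thm:compact}.

\subsection{From the cross-polytope to realizable distributions}

Fix $d\geq1$, and let $U=\{\pm1,\ldots,\pm(d+1)\}$. Let $L$ be the complex of nonempty sets $\sigma\subseteq U$ with $\sigma\cap-\sigma=\emptyset$. This is the boundary of the cross-polytope, and we identify it with $\Sp^d$ so that $u\mapsto-u$ induces the antipodal map. In this subsection, $V_n$, $\cF_n$ and $K_n$ stand for $V_n(U)$, $\cF_n(U)$ and $K_n(U)$.

Define an involution $\tau$ on $V_0$ by $\tau u=-u$, and on $V_{n+1}$ by $\tau A=\{\tau v:v\in A\}$. By induction, $\tau$ carries $V_n(\sigma)$ to $V_n(-\sigma)$ and $\cF_n(\sigma)$ to $\cF_n(-\sigma)$, for every nonempty $\sigma\subseteq U$. It thus acts simplicially on $K_n$, and it commutes with $\iota$. We extend it to $SK_n$ by
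\[
\tau(\mu,t)=(\tau\mu,-t).
\]
This extension commutes with $S\iota$ and carries $SK_n(\sigma)$ to $SK_n(-\sigma)$.

\begin{lemma}[Extension along skeleta]\label{lem:extension}
There is a map $f:L\to SK_d$ such that $f(-x)=\tau f(x)$ for all $x$, and $f(\sigma)\subseteq SK_d(\sigma)$ for every simplex $\sigma$ of $L$.
\end{lemma}

\begin{proof}
For $n=0,\ldots,d$, we construct a map $f_n$ from the $n$-skeleton of $L$ to $SK_n$ such that $f_n(-x)=\tau f_n(x)$, and $f_n(\sigma)\subseteq SK_n(\sigma)$ for every simplex $\sigma$ of dimension at most $n$. Start with $f_0(u)=(u,0)$.

Given $f_n$, put $f_{n+1}=S\iota\circ f_n$ on the $n$-skeleton, where both requirements continue to hold. The simplices of dimension $n+1$ come in pairs $\{\sigma,-\sigma\}$ with $\sigma\neq-\sigma$. Choose one simplex $\sigma$ from each pair. By Lemma~\ref{lem:tower}~\ref{i:mono}, the map $f_n$ sends the boundary of $\sigma$ into $SK_n(\sigma)$. By Lemma~\ref{lem:null}, the restriction of $f_{n+1}$ to this boundary is null-homotopic in $SK_{n+1}(\sigma)$. It therefore extends to a map $\sigma\to SK_{n+1}(\sigma)$.

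For $x\in-\sigma$, put $f_{n+1}(x)=\tau f_{n+1}(-x)$. This point lies in $SK_{n+1}(-\sigma)$, and on the boundary of $-\sigma$ it agrees with the value already assigned. This completes the definition of $f_{n+1}$. Take $f=f_d$.
\end{proof}

It remains to read the points of the suspension as labeled distributions.

\mainsd*

\begin{proof}
Let $\cH_d$ be the class on $V_d$ consisting of $\emptyset$, $V_d$ and all intersections of members of $\cF_d$. It is intersection-closed. Suppose that $v_1,v_2,v_3\in V_d$ and $H_1,H_2,H_3\in\cH_d$ satisfy $v_i\in H_j$ if and only if $i\neq j$. Then $H_j$ is neither $\emptyset$ nor $V_d$, so there is $F_j\in\cF_d$ with $H_j\subseteq F_j$ and $v_j\notin F_j$. The sets $F_1,F_2,F_3$ form a copy of $J_3$ on the same three points, contrary to Lemma~\ref{lem:tower}~\ref{i:free}. Hence $\cH_d$ is $J_3$-free.

Let $\nu$ be the uniform probability vector on $V_d$. Define $\Phi:SK_d\to\R^{V_d}$ by
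\[
\Phi(\mu,t)=
\begin{cases}
(2-t)\,\mu+(t-1)\,\nu, & 1\leq t\leq2,\\[3pt]
\frac{1+t}{2}\,\mu-\frac{1-t}{2}\,\tau\mu, & -1\leq t\leq1,\\[3pt]
-(2+t)\,\tau\mu+(1+t)\,\nu, & -2\leq t\leq-1.
\end{cases}
\]
The formulas agree at $t=\pm1$ and do not depend on $\mu$ at $t=\pm2$, so $\Phi$ is well defined and continuous. Substitution gives $\Phi(\tau\mu,-t)=-\Phi(\mu,t)$. With $f$ as in Lemma~\ref{lem:extension}, the map $g=\Phi\circ f$ therefore satisfies $g(-x)=-g(x)$.

We check that $g(x)\in\Delta(\cH_d)$. Let $\sigma$ be a simplex of $L$ containing $x$, and write $f(x)=(\mu,t)$ with $\mu\in K_d(\sigma)$.
\begin{itemize}
\item If $t\geq1$, then $g(x)$ is a probability vector, and $V_d$ realizes it.
\item If $t\leq-1$, then $g(x)$ is the negative of a probability vector, and $\emptyset$ realizes it.
\item If $|t|\leq1$, choose $F\in\cF_d(\sigma)$ containing the support of $\mu$. We have $F\in\cH_d$ by Lemma~\ref{lem:tower}~\ref{i:mono}. The vector $\tau\mu$ is supported in $V_d(-\sigma)$, which is disjoint from $F\subseteq V_d(\sigma)$ by Lemma~\ref{lem:tower}~\ref{i:disj}. Hence $\|g(x)\|_1=1$, and $F$ realizes $g(x)$.
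\end{itemize}
Thus $\sd(\cH_d)\geq d$.
\end{proof}

Since $|V_{n+1}|<2^{|V_n|}$, the size $N$ of the domain satisfies $\log^*N\leq d+\log^*(2d+2)$. This gives the bound $\sd(\cH_d)\geq(1-o(1))\log^*N$ stated in the introduction.

\subsection{Linear classifiers with margin}

The passage between antipodal maps and disambiguations is due to Chornomaz, Moran and Waknine~\cite{CMW25}. We include both directions, as they are short.

\mainsphere*

\begin{proof}
Let $g:\Sp^d\to\Delta(\cH_d)$ be an antipodal map given by Theorem~\ref{thm:sd}, and let $N$ be the size of the domain of $\cH_d$. By uniform continuity, there is $0<\varepsilon_d<\pi/2$ such that $\|g(x)-g(y)\|_\infty<1/N$ whenever $\dist(x,y)\leq\varepsilon_d$.

For each $x\in\Sp^d$, choose $H_x\in\cH_d$ realizing $g(x)$. For each $y\in\Sp^d$, choose a point $v(y)$ with $|g(y)_{v(y)}|\geq1/N$. Define
\[
c(x,y)=
\begin{cases}
0, & g(y)_{v(y)}>0\ \text{ and }\ v(y)\in H_x,\\
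0, & g(y)_{v(y)}<0\ \text{ and }\ v(y)\notin H_x,\\
1, & \text{otherwise}.
\end{cases}
\]
If $\dist(x,y)\leq\varepsilon_d$, then $g(x)_{v(y)}$ is nonzero and has the sign of $g(y)_{v(y)}$, so $c(x,y)=0$. If $\dist(x,y)\geq\pi-\varepsilon_d$, then $\dist(-x,y)\leq\varepsilon_d$. In this case $g(x)_{v(y)}=-g(-x)_{v(y)}$ is nonzero and has the opposite sign, so $c(x,y)=1$. Hence $c$ disambiguates $M_\varepsilon^d$ for every $\varepsilon\leq\varepsilon_d$. It arises from a submatrix of the incidence matrix of $\cH_d$ by repeating rows and columns and complementing some columns. Its VC-dimension is therefore at most $2$.

For the lower bound, let $c$ be any disambiguation of $M_\varepsilon^d$. Choose a finite set $Y\subseteq\Sp^d$ such that the open balls of radius $\varepsilon$ around its points cover the sphere. Let $\mu_x$ be the probability vector on $Y$ proportional to $y\mapsto\max\{0,\varepsilon-\dist(x,y)\}$. The supports of $\mu_x$ and $\mu_{-x}$ are disjoint, and the set $\{y\in Y:c(x,y)=0\}$ realizes $(\mu_x-\mu_{-x})/2$. These sets thus form a class of spherical dimension at least $d\geq2$. A class of VC-dimension at most $1$ has spherical dimension at most $1$~\cite[Theorem~2]{CMW25}, so $c$ has VC-dimension at least $2$.
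\end{proof}

\subsection{Compact metric spaces}

The two poles of the suspension are shared by all the spaces $SK_n(\sigma)$, so they cannot keep arbitrary distant regions apart. We replace them by one pole for each point of a fine net. This costs one unit of VC-dimension.

\maincompact*

\begin{proof}
We may assume that $X$ is nonempty. Choose a finite set $U\subseteq X$ such that the open balls of radius $\eta/2$ around its points cover $X$. Let $P$ be the full simplex on $U$, of dimension $m=|U|-1$. Let $\phi(x)\in P$ be the probability vector proportional to $u\mapsto\max\{0,\eta/2-\dist(x,u)\}$, and let $\sigma_x$ be its support. The map $\phi$ is continuous, and $\sigma_x\cap\sigma_y=\emptyset$ whenever $\dist(x,y)\geq\eta$.

Take a new point $u'$ for each $u\in U$. For nonempty $\sigma\subseteq U$, write $\sigma'=\{u':u\in\sigma\}$, and put
\[
W_n(\sigma)=V_n(\sigma)\sqcup\sigma',
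\qquad
\cG_n(\sigma)=\{F\cup\{u'\}:F\in\cF_n(\sigma),\ u\in\sigma\}.
\]
The complex of this cover is $C_n(\sigma)=K_n(\sigma)*\sigma'$. By Lemma~\ref{lem:tower}, the families $\cG_n(\sigma)$ increase with $\sigma$, and disjoint sets $\sigma$ give disjoint sets $W_n(\sigma)$. A set shattered by $\cG_m(U)$ has at most one point in $U'$. Its remaining points are shattered by the $J_3$-free family $\cF_m(U)$, so there are at most two of them. Hence $\cG_m(U)$ has VC-dimension at most $3$.

We construct maps $f_n$ from the $n$-skeleton of $P$ to $C_n(U)$ with $f_n(\sigma)\subseteq C_n(\sigma)$ for every face $\sigma$ of dimension at most $n$. Put $f_0(u)=u$. Given $f_n$, put $f_{n+1}=(\iota*\id)\circ f_n$ on the $n$-skeleton. If $\sigma$ has dimension $n+1$, then $f_n$ sends its boundary into $C_n(\sigma)$. By Lemma~\ref{lem:null} with $Q=\sigma'$, the restriction of $f_{n+1}$ to this boundary is null-homotopic in $C_{n+1}(\sigma)$, so it extends to a map $\sigma\to C_{n+1}(\sigma)$. The map $g=f_m\circ\phi$ then satisfies $g(x)\in C_m(\sigma_x)$ for all $x\in X$.

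Let $N=|W_m(U)|$. By compactness, there is $\varepsilon>0$ such that $\|g(x)-g(y)\|_\infty<1/N$ whenever $\dist(x,y)\leq\varepsilon$. For each $x$, choose $G_x\in\cG_m(\sigma_x)$ containing the support of $g(x)$. For each $y$, choose $w(y)\in W_m(\sigma_y)$ with $g(y)_{w(y)}\geq1/N$. Put $c(x,y)=0$ if $w(y)\in G_x$, and $c(x,y)=1$ otherwise.

All the sets $G_x$ belong to $\cG_m(U)$, so $c$ has VC-dimension at most $3$. If $\dist(x,y)\leq\varepsilon$, then $g(x)_{w(y)}>0$, and $c(x,y)=0$. If $\dist(x,y)\geq\eta$, then $W_m(\sigma_y)$ is disjoint from $G_x\subseteq W_m(\sigma_x)$, and $c(x,y)=1$.
\end{proof}

\appendix

\section{The embedding claim for intersection-closed classes}\label{sec:rr}

The proof of \cite[Theorem~4.4]{RR22} enlarges an intersection-closed class $\mathcal C$ as follows. Fix an arbitrary order on the domain. For each pair $B\subsetneq A$ of members of $\mathcal C$, delete the elements of $A\setminus B$ from $A$ in increasing order, and add every set met along the way. Call the resulting class $\mathcal C^*$. Lemma~4.5 of that paper asserts that $\mathcal C^*$ is intersection-closed, and this is used to conclude that $\mathcal C^*$ is extremal.

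Take $\mathcal C=\{\emptyset,12,1234\}$ on the domain $1<2<3<4$, writing sets as strings. This class is a chain, so it is intersection-closed. Its three pairs produce the sequences
\[
1234,\ 234,\ 34,\ 4,\ \emptyset;
\qquad
1234,\ 124,\ 12;
\qquad
12,\ 2,\ \emptyset.
\]
Thus $\mathcal C^*$ contains $234$ and $124$, but not their intersection $24$. It is not extremal either. It has eight members, and it shatters at least nine sets: the empty set, the four singletons, and the pairs $13$, $14$, $23$ and $24$. The proof of the lemma treats the deleted elements as an initial segment of $A$, whereas they only form an initial segment of $A\setminus B$.

Since $\cH_d$ is intersection-closed, Corollary~\ref{cor:applications} shows that the theorem cannot be recovered by another construction or with a larger bound. The corollary also refutes \cite[Theorem~1.7]{BHHLT26b}, which is deduced there from the embedding claim. That statement bounds the list replicability number by $11s+1$, where $s$ is the minimum star number. A $J_3$-free class has $s\leq2$, as one sees by taking the all-ones labeling as the center of the star.

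\end{document}
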